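\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\Y}{\mathcal Y}
\newcommand{\K}{\mathcal K}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\ml}{\langle}
\newcommand{\mr}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Prescribed Ricci curvature and open Einstein manifolds]{Prescribed Ricci curvature outside a totally disconnected set and Einstein metrics on open manifolds}
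\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in dimension at least four, every non-degenerate symmetric tensor field is the Ricci curvature of a continuous metric outside a closed totally disconnected set of measure zero. Such metrics are $C^0$-dense, and the same holds for the Einstein equation. As an application, we show that every open manifold of dimension at least four carries an Einstein metric with any given Einstein constant.
\end{abstract}

\maketitle

Given a symmetric $(0,2)$-tensor field $T$ on a manifold $M$, one would like to find a Riemannian metric $g$ with
\begin{equation}\label{eq_T}\tag{R}
\Ric(g)=T.
\end{equation}
DeTurck~\cite{D81} showed that this is possible near every point at which $T$ is non-degenerate. On a closed manifold there are obstructions~\cite{DKo84}, and one usually replaces $T$ by $cT$ with $c$ an unknown constant. In this form the problem has been solved for tensors close to the round metric~\cite{H84} and has been studied in depth on homogeneous spaces; see~\cite{P16,BP21,PZ22}. In particular, Pulemotov and Ziller~\cite{PZ23} describe how invariant solutions appear and how they escape to infinity as $T$ varies. They point out that, when no invariant solution exists, DeTurck's theorem still supplies solutions in a neighborhood of each point.

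Much less is known about the range between a neighborhood of a point and the whole manifold. There are solutions near the boundary of a manifold~\cite{P13}. For the Einstein equation
\begin{equation}\label{eq_E}\tag{E}
\Ric(g)=\lambda g,
\end{equation}
there are solutions near an analytic hypersurface~\cite{K81}. It is thus natural to ask on how large a part of $M$ these equations can be solved if one assumes no symmetry, and whether the topology of $M$ or the size of $T$ stands in the way.

Our main result answers this question in dimension at least four. Manifolds are connected and have no boundary unless we say otherwise, and a \emph{ball} is a smoothly embedded closed ball of full dimension.

\begin{main}\label{main_A}
Let $M$ be a manifold of dimension $n\ge4$. Consider either equation~\eqref{eq_T}, with $T$ smooth and non-degenerate of any signature, or equation~\eqref{eq_E}, with any $\lambda\in\R$. For every metric $g_0$ and every continuous function $\e>0$ on $M$, there exist a continuous metric $g$ on $M$ with $|g-g_0|_{g_0}<\e$ and a closed totally disconnected set $C$ of measure zero such that $g$ is smooth and satisfies the equation on $M\setminus C$.

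Moreover, $C$ is covered by the interiors of a locally finite family of disjoint balls whose total volume is as small as we wish.
\end{main}

In particular, the constant $c$ is not needed. On a closed manifold, the balls can be joined to form a single one, and we obtain the following.

\begin{cor*}
Let $M$ be closed of dimension $n\ge4$, and consider either of the equations in Theorem~\ref{main_A}. Every metric on $M$ is a $C^0$-limit of smooth metrics, each of which satisfies the equation outside one ball. The volumes of these balls tend to zero.
\end{cor*}

On a non-compact manifold, the balls can be pushed to infinity. Since~\eqref{eq_E} is invariant under diffeomorphisms, the exceptional set then disappears altogether.

\begin{main}\label{main_B}
Every non-compact manifold of dimension $n\ge4$ admits, for each $\lambda\in\R$, a smooth metric with $\Ric(g)=\lambda g$. The same is true of every compact manifold of dimension $n\ge 4$ with non-empty boundary.
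\end{main}

Thus there is no topological obstruction to the existence of a Ricci-flat metric on an open manifold of dimension at least four. The metrics in Theorem~\ref{main_B} are in general incomplete, as they must be if $\lambda>0$. Likewise, the set $C$ in Theorem~\ref{main_A} cannot in general be empty; see Section~\ref{sec_examples}. We do not decide for which $T$ the equation $\Ric(g)=cT$ has a smooth solution on a closed manifold, and our method does not cover dimension three.

Let us compare these theorems with earlier flexibility results. Gromov's $h$-principle~\cite{G86} yields metrics of positive and of negative Ricci curvature on every open manifold, and Lohkamp~\cite{L95} proved that the latter are $C^0$-dense on any manifold of dimension at least three. Both results concern inequalities. Solutions of~\eqref{eq_E} are analytic, so they cannot be modified on one part of a connected set and left alone on another. If an open manifold is parallelizable, one can immerse it in a space form~\cite{Ph67} and pull back the metric, but this is impossible as soon as a real Pontryagin class is non-zero. B\"ar and Hanke~\cite{BH22} construct $C^{1,1}$ metrics of constant curvature on an open dense set by modifying a metric near a dense set of points. In contrast, the solutions in Theorem~\ref{main_A} live on a connected set that contains a copy of $M$ with at most one point removed. We are not aware of an earlier result that covers all open manifolds.

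Our strategy is to solve the equation near the $(n-1)$-skeleton of a triangulation and then to repeat this in the holes that remain. We regard the error in the equation as a stress tensor, which the Bianchi identity forces to be in equilibrium. If it exerts no force across the faces of the triangulation, then its part in each simplex is in equilibrium by itself, and we can shrink that part away from the faces. This changes the error only slightly in $L^p$. An implicit function theorem on a closed manifold therefore applies, and no estimates on thin domains are needed. Working in $L^p$ also means that no conditions arise in codimension two or higher.

The requirement that no force be exerted across a face is given by the Gauss and Codazzi constraints. On a small piece of a face, their linearization has a finite-dimensional cokernel, and we cancel the resulting obstructions with quadratic terms. This idea is borrowed from the gluing of initial data in general relativity, in particular from Czimek--Rodnianski~\cite{CR22} and Mao--Oh--Tao~\cite{MOT23}, who build on~\cite{CS06,CD03}. In that setting the quadratic contribution to the energy has a sign. In Riemannian signature it takes both signs, and this is the source of the flexibility in our theorems.

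Section~\ref{sec_prelim} sets up a variational system that contains both equations and collects the linear facts we need. We solve the constraints in Section~\ref{sec_constraints} and produce solutions near a skeleton in Section~\ref{sec_skeleton}. The main theorems are proved in Section~\ref{sec_proofs}, and Section~\ref{sec_examples} contains examples.

\section{Preliminaries}\label{sec_prelim}

Throughout, $n\ge4$, $p>n$ and $q=p/(p-1)$. Thus $W^{2,p}$ embeds in $C^{1,\alpha}$ for some $\alpha>0$. We write $S_g$ for the scalar curvature.

Fix $\lambda\in\R$ and a pseudo-Riemannian manifold $(N,T)$. For~\eqref{eq_T} we take $N=M$ and $\lambda=0$, and for~\eqref{eq_E} we let $N$ be a point. A \emph{pair} $u=(g,\phi)$ on an $n$-manifold $X$ consists of a Riemannian metric $g$ and a map $\phi\colon X\to N$. We call $u$ a \emph{solution} on a subset of $X$ if
\begin{equation}\label{system}
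\Ric(g)=\lambda g+\phi^*T\qquad\text{and}\qquad \Delta_g\phi=0
\end{equation}
almost everywhere on this subset, where $\Delta_g\phi$ is the tension field. The use of $\phi$ is a form of DeTurck's trick.

System~\eqref{system} is the Euler--Lagrange equation of $\int(S_g-\tr_g\phi^*T-(n-2)\lambda)\,dv_g$. Indeed, let
$$
P=\Ric(g)-\lambda g-\phi^*T\qquad\text{and}\qquad \GG=P-\tfrac12(\tr_gP)g.
$$
The first variation in the direction $v=(h,\psi)$ is the integral of
$$
E(u)\cdot v=\big(-\ml\GG,h\mr_g+2T(\Delta_g\phi,\psi)\big)\,dv_g,
$$
and we denote this integral by $\ml E(u),v\mr$. Using the exponential map of an auxiliary Riemannian metric on $N$, we identify pairs near a smooth pair $(g_0,\phi_0)$, as well as their variations, with sections of $\V=S^2T^*X\oplus\phi_0^*TN$. Then $E$ is a quasilinear operator of second order with values in $\V^*$-valued densities. If $X$ is closed, $E$ is a smooth map from an open subset of $W^{2,p}$ to $L^p$.

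For a vector field $Y$, set $\LL_Yu=(\LL_Yg,d\phi(Y))$. The Bianchi identity reads $\Div\GG=-T(\Delta_g\phi,d\phi(\cdot))$. Consequently, if $u$ and $Y$ are smooth and $\Omega$ is a compact Lipschitz domain with outer normal $\nu$, then
\begin{equation}\label{stokes}
\int_\Omega E(u)\cdot\LL_Yu=-2\int_{\partial\Omega}\GG(\nu,Y)\,dA.
\end{equation}
If $X$ is closed, approximation yields
\begin{equation}\label{noether}
\ml E(u),\LL_Yu\mr=0\qquad\text{for all } u\in W^{2,p},\ Y\in W^{1,q}.
\end{equation}

\begin{lem}\label{lem_smooth}
Let $u\in W^{2,p}_{\rm loc}$ be a solution on an open set $U\subset X$.
\begin{enumerate}
\item If $A\subset U$ is compact, there are diffeomorphisms $f$ of $X$, equal to the identity outside a compact subset of $U$ and arbitrarily close to it in $W^{3,p}$, such that $f^*u$ is smooth near $A$.
\item There are diffeomorphisms $f$ of $U$, arbitrarily close to the identity in the strong $C^1$ topology, such that $f^*u$ is smooth on $U$.
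\item If $\phi$ is a $C^1$ diffeomorphism, then $(\phi^{-1})^*g$ is smooth on $\phi(U)$.
\end{enumerate}
\end{lem}

\begin{proof}
Harmonic coordinates for $g$ are of class $W^{3,p}$. In these coordinates~\eqref{system} is an elliptic system, so $g$ and $\phi$ are smooth; cf.~\cite{DKa81}. This implies~(3). It also shows that the harmonic charts define a second smooth structure on $U$. The identity map from the given structure to the second one is a diffeomorphism of class $W^{3,p}_{\rm loc}$. Mollifying it near $A$, or on all of $U$, gives (1) and~(2).
\end{proof}

We turn to the operator $Y\mapsto\LL_Yu$. Let $\Omega$ be a bounded convex domain in Euclidean space and $j\in\{-1,0,1\}$. There exists a bounded linear operator
\begin{equation}\label{poincare}
W^{j-1,q}(\Omega)\to W^{j,q}(\Omega)\quad\text{that sends $\nabla f$ to $f$ modulo constants;}
\end{equation}
see~\cite{CM10}. Recall also that the second derivatives of a 1-form $Y^\flat$ are linear combinations of the first derivatives of its symmetrized gradient $\sym\partial Y^\flat$. Together with~\eqref{poincare}, this shows that $\sym\partial\colon W^{1,q}(\Omega)\to L^q(\Omega)$ has a left inverse modulo operators of finite rank. In particular, Korn's inequality holds. Fix a continuous fiber metric on $\V$ and a volume density, and write $v^\flat$ for the $\V^*$-valued density dual to a section $v$.

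\begin{lem}\label{lem_killing}
Let $u=(g,\phi)$ be of class $W^{2,p}$.
\begin{enumerate}
\item Suppose that $Y\in W^{1,q}_{\rm loc}$ satisfies $\LL_Yg=0$ on a connected open set and vanishes on a non-empty open subset of it. Then $Y$ vanishes on the whole set.
\item If $g$ has no non-zero Killing field on an $n$-simplex $\sigma$, then the operator $Y\mapsto\LL_Yu$ from $W^{1,q}(\sigma)$ to $L^q(\sigma)$ has a bounded left inverse.
\item Suppose that $X$ is closed and $g$ has no non-zero Killing field. For every $z\in L^q$ there is a unique $Z\in W^{1,q}$ with $\ml(\LL_\omega u)^\flat,z-\LL_Zu\mr=0$ for all vector fields $\omega\in W^{1,p}$.
\end{enumerate}
\end{lem}

\begin{proof}
In a chart, $\LL_Yg=2\sym\partial Y^\flat-2\Gamma Y^\flat$, where $Y^\flat=g(Y,\cdot)$ and the Christoffel symbols $\Gamma$ are continuous. Let $Y$ be a Killing field that vanishes on a coordinate ball $B_r$. Korn's inequality and scaling give
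$$
\|Y^\flat\|_{L^q(B_{2r})}\le cr\|\sym\partial Y^\flat\|_{L^q(B_{2r})}\le c'r\|Y^\flat\|_{L^q(B_{2r})}.
$$
Hence $Y$ vanishes on $B_{2r}$ if $r$ is smaller than a locally uniform constant, and (1) follows. The operator in~(2) is injective and has a left inverse modulo compact operators, so it has a left inverse. In~(3) we must solve a strongly elliptic system in divergence form with continuous coefficients. By the $L^q$ theory of such systems, it has index zero and its kernel lies in $W^{1,2}$. Taking $\omega=Z$ shows that the kernel is trivial.
\end{proof}

We will use the implicit function theorem in the following form, due to Graves~\cite{Gr50}.

\begin{lem}\label{lem_ift}
Let $\Psi_t$ be a family of $C^1$ maps from a neighborhood of a point $x_0$ in a Banach space to another Banach space. Assume that $\Psi_t(x_0)\to0$ as $t\to0$, and that $D\Psi_t(x)$ converges in norm to a surjective operator as $(t,x)\to(0,x_0)$. Then, for small $t$, there exist points $x_t\to x_0$ such that $\Psi_t(x_t)=0$ and $D\Psi_t(x_t)$ is surjective.
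\end{lem}

Finally, we introduce the non-degeneracy condition that will be carried through our induction. Let $u$ be a solution on a compact set $A$. We say that $A$ is \emph{regular} for $u$ if every section $z\in L^q$ of $\V$ that vanishes off $A$ and satisfies
$$
\ml E'(u)v,z\mr=0\qquad\text{for all } v\in W^{2,p}
$$
has the form $z=\LL_Zu$, where $Z\in W^{1,q}$ vanishes off $A$. This condition depends only on $u_{|A}$ and on an arbitrarily small neighborhood of $A$ in $X$. It is invariant under diffeomorphisms of class $W^{3,p}$. The empty set is regular, and so is a finite disjoint union of regular sets.

\begin{lem}\label{lem_regular}
\begin{enumerate}
\item Let $A$ be regular and $A'\subset A$ compact. If every component of $X\setminus A'$ meets $X\setminus A$, then $A'$ is regular.
\item If $u$ is a smooth solution near a ball $B$ and $d\phi$ is invertible there, then $B$ is regular.
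\end{enumerate}
\end{lem}

\begin{proof}
In~(1), a section $z$ as above that vanishes off $A'$ equals $\LL_Zu$ with $Z=0$ off $A$. On $X\setminus A'$ the field $Z$ is Killing, so it vanishes by Lemma~\ref{lem_killing}(1).

In~(2), the operator $E'(u)$ is formally self-adjoint near $B$, being the Hessian of a functional at a critical point. Thus $z=(h,\psi)$ solves the linearization of~\eqref{system} in the sense of distributions. The second equation is elliptic in $\psi$ and of first order in $h$, so $\psi\in W^{1,q}$. Put $Z=(d\phi)^{-1}\psi$. Then $z-\LL_Zu=(h',0)$ is again a solution of the linearized system supported in $B$. The second equation now says that
$$
d\phi\big(\Div h'-\tfrac12\nabla\tr h'\big)=-\ml h',\nabla d\phi\mr,
$$
so $\Div h'-\frac12\nabla\tr h'$ is an algebraic expression in $h'$. Substituting this into the linearized Ricci equation shows that $\nabla^*\nabla h'$ is a linear expression in $h'$ and $\nabla h'$ with smooth coefficients. Hence $h'$ is smooth, and $h'=0$ by unique continuation~\cite{A57}.
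\end{proof}

\section{The constraint equations}\label{sec_constraints}

Let $m=n-1\ge3$. Near a hypersurface $D$, write a smooth metric in Gaussian coordinates as $g=dy^2+\gamma_y$. Put $\nu=\partial_y$, $\gamma=\gamma_0$ and $k=\frac12\partial_y\gamma_y|_{y=0}$. The Gauss and Codazzi equations give
\begin{equation}\label{gauss}
\big(-2\GG(\nu,\nu),\,\GG(\nu,\cdot)_{|D}\big)=\Phi_\theta(\gamma,k):=\Phi(\gamma,k)+(\theta_0-\tr_\gamma\theta_1,\theta_2),
\end{equation}
where
$$
\Phi(\gamma,k)=\big(S_\gamma+|k|^2-(\tr k)^2,\ \Div k-d\tr k\big),
$$
and $\theta_0=\phi^*T(\nu,\nu)-(n-2)\lambda$, $\theta_1=\phi^*T_{|D}$ and $\theta_2=-\phi^*T(\nu,\cdot)_{|D}$.

For an $m$-simplex $\tau\subset\R^m$, let $\W(\tau)=W^{2,p}_0(\tau)\times W^{1,p}_0(\tau)$ be the space of variations of $(\gamma,k)$ that vanish at the boundary. The map $\Phi_\theta$ is smooth from $W^{2,p}\times W^{1,p}$ to $L^p$. We first show that all nearly flat data can be corrected within $\W(\tau)$.

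\begin{prop}\label{prop_flat}
Let $e$ be a metric with constant coefficients on $\tau$, and let $\eta>0$. If $(\gamma,k,\theta)$ is sufficiently close to $(e,0,0)$ in $C^2$, there exists $w\in\W(\tau)$ with $\|w\|<\eta$ such that $\Phi_\theta((\gamma,k)+w)=0$ and the derivative $D\Phi_\theta\colon\W(\tau)\to L^p$ at this point is surjective.
\end{prop}

\begin{proof}
By Lemma~\ref{lem_ift}, it suffices to treat the case $(\gamma,k,\theta)=(e,0,0)$. We may assume that $e$ is the standard metric. For $w=(h,k)$, expand
$$
\Phi((e,0)+tw)=tLw+t^2Q(w)+O(t^3).
$$
The linear term is
$$
Lw=\big(\partial_i\partial_jh_{ij}-\Delta\tr h,\ \Div k-d\tr k\big),
$$
and its adjoint is
$$
L^*(f,Y)=\big(\nabla^2f-(\Delta f)e,\ -\sym\partial Y+(\Div Y)e\big).
$$
This expression determines $\nabla^2f$ and $\sym\partial Y$ algebraically. By~\eqref{poincare}, the operator $L^*\colon L^q\to\W(\tau)^*$ has closed range. Its kernel $\K$ consists of the pairs $(f,Y)$ with $f$ affine and $Y$ a Euclidean Killing field. Therefore the range of $L$ is the annihilator of $\K$. Define $\bar Q(w)\in\K^*$ by
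$$
\bar Q(w)(\kappa)=\int_\tau Q(w)\cdot\kappa\,dx.
$$
Our goal is to find a zero of $\bar Q$ in $\ker L$ at which its derivative is surjective.

There exists a non-zero smooth tensor field $h_0$ with compact support on $\R^m$ that is trace-free and divergence-free. To see this, put $a=(\xi_2,-\xi_1,0,\dots,0)$ and
$$
s(\xi)=(m-1)|\xi|^2a\otimes a-|a|^2\big(|\xi|^2e-\xi\otimes\xi\big).
$$
Then $\tr s(\xi)=0$ and $s(\xi)\xi=0$, and $s\ne0$ because $m\ge3$. We apply the operator $s(\partial)$ to a bump function.

Let $h$ and $k$ be compactly supported, trace-free and divergence-free. Then $L(h,k)=0$, and
\begin{equation}\label{charge}
c(h,k):=\int_{\R^m}Q(h,k)\,dx=\Big(\int|k|^2-\tfrac14|\nabla h|^2,\ \Big(-\tfrac12\int\ml k,\partial_ih\mr\Big)_{i=1}^m\Big).
\end{equation}
The first component comes from the second variation of the total scalar curvature at a flat metric. The second comes from the identity $\int\Div\pi\,(\partial_i)\,dv_\gamma=-\frac12\int\ml\pi,\partial_i\gamma\mr\,dv_\gamma$ with $\pi=k-(\tr k)\gamma$. In both cases the integrand is $O(t^2)$, so the change in the volume form does not contribute.

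Now consider the $2m+2$ pairs
$$
(h_0,0),\qquad(0,h_0),\qquad(h_0,\pm\partial_jh_0),\quad j=1,\dots,m.
$$
For the first two, $c$ is a negative and a positive multiple of $(1,0)$, respectively. For the others, the second component of $c$ is $\mp\frac12$ times a column of the positive-definite matrix $\int\ml\partial_ih_0,\partial_jh_0\mr$. Hence these $2m+2$ vectors \emph{positively span} $\R^{1+m}$, that is, every vector is a combination of them with non-negative coefficients.

For one of these pairs $w=(h,k)$ and an interior point $x$ of $\tau$, put
$$
w_{x,r}=\big(h(\tfrac{\cdot-x}r),\ r^{-1}k(\tfrac{\cdot-x}r)\big).
$$
As $r\to0$, the functional $r^{2-m}\bar Q(w_{x,r})$ converges to $\kappa\mapsto c(w)\cdot\kappa(x)$. The elements of $\K$ are affine maps, so they are determined by their values at $m+1$ affinely independent points. If $x$ runs over such points and $w$ over the above pairs, the limit functionals therefore positively span $\K^*$. This is an open condition. Moving the centers apart and taking $r$ small, we obtain $w_1,\dots,w_l\in\ker L$ with disjoint supports in the interior of $\tau$ such that the $\bar Q(w_i)$ positively span $\K^*$. In particular, there exist $b_i^0>0$ with $\sum(b_i^0)^2\bar Q(w_i)=0$.

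Set $w(b)=\sum b_iw_i$, so that $Q(w(b))=\sum b_i^2Q(w_i)$. The map
$$
\Psi_t(b,w')=t^{-2}\Phi\big((e,0)+tw(b)+t^2w'\big),\qquad(b,w')\in\R^l\times\W(\tau),
$$
extends smoothly to $t=0$, where it equals $Lw'+Q(w(b))$. Since $\bar Q(w(b^0))=0$, the map $\Psi_0$ has a zero with $b=b^0$. The image of its derivative at this zero contains the annihilator of $\K$ and all the $Q(w_i)$, so it is all of $L^p$. By Lemma~\ref{lem_ift}, for small $t\ne0$ the map $\Psi_t$ has a nearby zero with surjective derivative. Then $w=tw(b)+t^2w'$ has the required properties.
\end{proof}

We now apply this to the faces of a triangulation. In the rest of this section and in the next one, we fix the following data:
\begin{itemize}
\item a closed $n$-manifold $X$ and a compact domain $A\ne X$ with smooth boundary, possibly empty or disconnected;
\item a smooth triangulation of $X$ in which $A$ is a subcomplex;
\item a smooth pair $u_0=(g_0,\phi_0)$ on $X$ that is a solution near $A$.
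\end{itemize}
We call the open $n$-simplices outside $A$ the \emph{holes}. Let $\Y=\bigoplus_\sigma W^{1,q}(\sigma)$ be the space of vector fields on the holes, with no matching condition between different holes. Define
$$
B(u,Y)=\sum_\sigma\int_\sigma E(u)\cdot\LL_Yu,\qquad Y\in\Y.
$$

\begin{prop}\label{prop_balanced}
For every $\eta>0$, there exists a pair $u_*=(g_*,\phi_0)\in W^{2,p}$, with $u_*=u_0$ on $A$ and $|g_*-g_0|<\eta$ on $X$, that has the following properties:
\begin{enumerate}
\item $B(u_*,Y)=0$ for all $Y\in\Y$.
\item Let $Y\in\Y$. If the derivative of $B(\cdot,Y)$ at $u_*$ annihilates all variations that vanish on $A$, then $Y\in W^{1,q}(X\setminus A)$.
\item The metric $g_*$ has no non-zero Killing field on any hole.
\end{enumerate}
\end{prop}

\begin{proof}
A generic metric has no local Killing fields; see~\cite{BCS05}. After a small perturbation in the interiors of the holes, we may thus assume that each hole contains a ball on which $g_0$ has no Killing fields. The changes made below do not affect these balls, so (3) will follow from Lemma~\ref{lem_killing}(1).

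Let $D$ be an $m$-dimensional face not contained in $A$. It lies between two holes. Identify $D$ with a Euclidean simplex, and let $(\gamma_0,k_0,\theta)$ be the data that $u_0$ induces on it. For $\delta=1/\ell$ with $\ell\in\mathbb N$, the edgewise subdivision~\cite{EG00} divides $D$ into simplices $\tau=x_0+\delta\tau_0$, where $\tau_0$ belongs to a finite list independent of $\ell$. The equation $\Phi_\theta=0$ on $\tau$ is equivalent to the same equation on $\tau_0$ for the rescaled data
$$
\big(\gamma_0(x_0+\delta x),\ \delta k_0(x_0+\delta x),\ \delta^2\theta(x_0+\delta x)\big).
$$
These data lie within $O(\delta)$ of $(\gamma_0(x_0),0,0)$ in $C^2$, and $\gamma_0(x_0)$ ranges over a compact set of constant metrics. Given $\eta'>0$, Proposition~\ref{prop_flat} therefore applies to all $\tau$ once $\delta$ is small. We obtain $w_*=(h_*,k_*)\in\W:=\bigoplus_\tau\W(\tau)$, with the sum running over the small simplices in all such faces, for which
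\begin{equation}\label{w_star}
\Phi_\theta((\gamma_0,k_0)+w_*)=0,\qquad D\Phi_\theta\text{ is surjective there},\qquad|h_*|+\delta|k_*|\le\eta'.
\end{equation}

Next, we extend elements of $\W$ to $X$. Let $\rho$ be a regularized distance to $\partial\tau$ on $\tau$. Thus $\rho$ is smooth, $\frac1c\dist(\cdot,\partial\tau)\le\rho\le\dist(\cdot,\partial\tau)$, and $|\nabla^j\rho|\le c\rho^{1-j}$ for $j=1,2$. Let $\chi$ be a cutoff function supported in $(-1,1)$ and equal to $1$ near $0$, and let $\zeta$ be a mollifier supported in the unit ball of $\R^m$. In the Gaussian coordinates $(x,y)$ of $g_0$ along $D$, define
$$
\Ext(h,k)=\chi\Big(\frac y{c_0\rho(x)}\Big)\Big(h(x)+2y\int k(x+y\xi)\zeta(\xi)\,d\xi\Big).
$$
A smooth triangulation is bi-Lipschitz. Hence we can choose $c_0<\frac12$, independently of $\delta$, so that the sets $\{|y|<c_0\rho\}$ are pairwise disjoint and meet neither $A$ nor any other face. For small $\delta$ they also miss the balls chosen above.

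The first derivatives of $y\int k(x+y\xi)\zeta\,d\xi$ are averages of $k$ over the ball of radius $|y|$ about $x$, as one sees by moving a derivative onto $\zeta$. Its second derivatives are averages of $\nabla k$. Hardy's inequality bounds the $L^p$ norms of $h/\rho^2$, $\nabla h/\rho$ and $k/\rho$ by the norm of $(h,k)$. It follows that $\Ext\colon\W\to W^{2,p}(X)$ is bounded. Moreover, $|\Ext(h,k)|\le c\sup(|h|+\delta|k|)$ with $c$ independent of $\delta$. Put
$$
u(w)=(g_0+\Ext w,\phi_0)\qquad\text{and}\qquad u_*=u(w_*).
$$
If $\eta'$ is small, then $g_*$ is a metric and $|g_*-g_0|<\eta$.

Suppose that $w$ is smooth, with compact support in the interior of each $\tau$. Then $u(w)$ is smooth and equals $u_0$ near $A$. Since $\Ext w$ has only tangential components, the coordinates $(x,y)$ remain Gaussian, and the data induced on the faces are $(\gamma_0,k_0)+w$ and $\theta$. By~\eqref{stokes} and~\eqref{gauss},
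\begin{equation}\label{B_faces}
B(u(w),Y)=\sum_D\int_D\Phi_\theta((\gamma_0,k_0)+w)\cdot\big([Y]^\nu,-2[Y]^\top\big)\,dA_{\gamma_0+h},
\end{equation}
where $w=(h,k)$, and $[Y]^\nu$ and $[Y]^\top$ are the normal and tangential parts of the trace of $Y$ from the side $y<0$ minus its trace from the side $y>0$. The faces in $\partial A$ do not contribute because $\GG=0$ near $A$. Both sides of~\eqref{B_faces} are continuous in $w\in\W$ and $Y\in\Y$, so the formula holds for all $w$ near $w_*$.

Now (1) follows from~\eqref{w_star}. In the situation of~(2), differentiate~\eqref{B_faces} at $w_*$. Since $D\Phi_\theta$ maps onto $L^p$, we find that $[Y]=0$ on every face $D$. Thus $Y\in W^{1,q}(X\setminus A)$.
\end{proof}

\section{Solutions near a skeleton}\label{sec_skeleton}

We keep the notation of Proposition~\ref{prop_balanced}. The following result is the inductive step in the proof of Theorem~\ref{main_A}.

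\begin{prop}\label{prop_step}
Assume that $A$ is regular for $u_0$, and let $\eta>0$. There exist a smooth pair $u^+=(g^+,\phi^+)$ on $X$ and a ball $B_\sigma$ in each hole $\sigma$ such that $u^+$ is a solution near
$$
A^+=X\setminus\bigcup_\sigma\Int B_\sigma,
$$
the set $A^+$ is regular for $u^+$, and
$$
\|g^+-g_0\|_{C^0(X)}+\|\phi^+-\phi_0\|_{C^1(X)}+\|u^+-u_0\|_{W^{2,p}(A)}<\eta.
$$
\end{prop}

\begin{proof}
Let $u_*$ be given by Proposition~\ref{prop_balanced}, with $|g_*-g_0|<\eta/2$. Identify each closed hole with a Euclidean simplex whose barycenter is the origin, and trivialize $\V$ over it. For small $t\ge0$, put $\sigma_t=(1-t)\sigma$. We will find solutions on
$$
A_t=X\setminus\bigcup_\sigma\sigma_t
$$
that converge to $u_*$ in $W^{2,p}$ as $t\to0$.

\smallskip
\emph{Step 1: the equation.}
Given a $\V^*$-valued density $F\in L^p$ on the holes, let $J_tF$ equal $F(x/(1-t))$ on each $\sigma_t$ and $0$ on $A_t$. For $u$ near $u_*$, define $D_{u,t}\colon\Y\to L^q$ by
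$$
(D_{u,t}Y)(x)=(\LL_{Y_t}u)((1-t)x),\qquad\text{where } Y_t(x)=Y(x/(1-t)).
$$
Write $D=D_{u_*,0}$. By Proposition~\ref{prop_balanced}(3) and Lemma~\ref{lem_killing}(2), the operator $D$ has a left inverse. Thus $D^*\colon L^p\to\Y^*$ has a right inverse $R$. For $(u,t)$ near $(u_*,0)$, the operator $D_{u,t}$ is close to $D$ in norm. Hence it is injective, and
$$
\Pi_{u,t}=I-R(D_{u,t}^*R)^{-1}D_{u,t}^*
$$
is a projection onto $\ker D_{u,t}^*$.

Let $F_*=E(u_*)$. It vanishes on $A$, and $D^*F_*=0$ by Proposition~\ref{prop_balanced}(1). For $a\in\ker D^*$, set
$$
F_t(u,a)=J_t\Pi_{u,t}(F_*+a).
$$
By construction, $F_t(u,a)$ vanishes on $A_t$ and annihilates $\LL_Zu$ for every $Z\in W^{1,q}(X)$. Together with~\eqref{noether}, this gives
\begin{equation}\label{identity}
\ml E(u)-F_t(u,a),\LL_Zu\mr=0\qquad\text{for all } u,\ a\text{ and } Z\in W^{1,q}(X).
\end{equation}

We consider the map
$$
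\Psi_t(u,\omega,a)=E(u)+(\LL_\omega u)^\flat-F_t(u,a)\in L^p,
$$
where $\omega\in W^{1,p}(X)$ is a vector field and $\flat$ is defined by $g_*$ and the auxiliary metric on $N$. Clearly, $\Psi_0(u_*,0,0)=0$. If $\Psi_t(u,\omega,a)=0$, then~\eqref{identity} with $Z=\omega$ shows that $\LL_\omega u=0$. The injectivity of $D_{u,t}$ and Lemma~\ref{lem_killing}(1) then give $\omega=0$. Therefore $E(u)=F_t(u,a)$, and $u$ is a solution on $A_t$.

\smallskip
\emph{Step 2: the linearization is surjective.}
Let $D'v$ be the derivative of $D_{u,0}$ at $u_*$ in the direction $v$. The derivative of $\Psi_0$ at $(u_*,0,0)$ is
$$
\Lambda(v,\omega,a)=E'(u_*)v+(\LL_\omega u_*)^\flat+R(D'v)^*F_*-a.
$$
The third term is bounded in terms of $\|v\|_{C^1}$, so it is compact on $W^{2,p}$.

For $v=(h,\psi)$ and $\omega=\Div h$, the first two terms form an elliptic operator of second order in $v$. Indeed, the principal symbol at a unit covector $\xi$ is block diagonal with respect to the following three subspaces.
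\begin{itemize}
\item On tensors with $h(\xi,\cdot)=0$, it is a non-zero multiple of $h\mapsto h-(\tr h)(g_*-\xi\otimes\xi)$. This map is invertible because $n\ne2$.
\item On tensors of the form $\xi\otimes\beta+\beta\otimes\xi$, only the second term contributes, and it is invertible.
\item On the component $\psi$, it is a non-zero multiple of $T$.
\end{itemize}
The leading coefficients are continuous and the others lie in $L^p$, so this operator is Fredholm from $W^{2,p}$ to $L^p$. It follows that $\Lambda(\cdot,\cdot,0)$ has closed range of finite codimension.

Suppose that $U\in L^q$ annihilates the range of $\Lambda$. Then $U$ annihilates $\ker D^*$. As $D$ has closed range, $U=\LL_Yu_*$ on the holes for some $Y\in\Y$. Using $D^*R=I$, we obtain
\begin{equation}\label{adjoint}
\ml E'(u_*)v,U\mr+\ml F_*,(D'v)Y\mr=0\qquad\text{for all } v\in W^{2,p}.
\end{equation}
If $v$ vanishes on $A$, the left-hand side is the derivative of $B(\cdot,Y)$ at $u_*$ in the direction $v$. By Proposition~\ref{prop_balanced}(2), we have $Y\in W^{1,q}(X\setminus A)$, and we can extend $Y$ to a field in $W^{1,q}(X)$. Differentiating~\eqref{noether} and using $E(u_*)=0$ on $A$, we find
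$$
\ml E'(u_*)v,\LL_Yu_*\mr+\ml F_*,(D'v)Y\mr=0.
$$
Compare this with~\eqref{adjoint}. The section $z=U-\LL_Yu_*$ vanishes off $A$ and annihilates the range of $E'(u_*)$. Since $A$ is regular and $u_*=u_0$ on $A$, we conclude that $z=\LL_Zu_*$ for some $Z\in W^{1,q}(X)$. Thus $U=\LL_{Y+Z}u_*$ on all of $X$. But $U$ also annihilates every $(\LL_\omega u_*)^\flat$. The uniqueness statement in Lemma~\ref{lem_killing}(3) gives $Y+Z=0$, so $U=0$.

Hence $\Lambda$ is surjective. It remains so when $a$ is restricted to a suitable finite-dimensional subspace of $\ker D^*$, which we do from now on.

\smallskip
\emph{Step 3: solving the equation.}
We check the hypotheses of Lemma~\ref{lem_ift}. The coefficients of $D_{u,t}$ are smooth functions of $t$, $x$ and the 1-jet of $u$ at $(1-t)x$. Since $W^{2,p}\subset C^{1,\alpha}$, the map $(u,a)\mapsto\Pi_{u,t}(F_*+a)$ and its derivative depend continuously on $(u,a,t)$, the latter in the operator norm. At $(u_*,0)$ and $t=0$ this derivative is compact. The operators $J_t$ are uniformly bounded on $L^p$ and converge strongly to $J_0$, so their compositions with a compact operator converge in norm. Therefore $\Psi_t(u_*,0,0)\to0$ as $t\to0$, and $D\Psi_t(u,\omega,a)\to\Lambda$ in norm as $(t,u,\omega,a)\to(0,u_*,0,0)$.

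For small $t>0$, Lemma~\ref{lem_ift} and Step~1 now yield zeros $(u_t,0,a_t)$ of $\Psi_t$ at which $D\Psi_t$ is surjective. The pair $u_t$ is a solution on $A_t$, and $u_t\to u_*$ in $W^{2,p}$.

\smallskip
\emph{Step 4: the set $A_t$ is regular for $u_t$.}
Let $z\in L^q$ vanish off $A_t$ and annihilate the range of $E'(u_t)$. By Lemma~\ref{lem_killing}(3), we can choose $Z$ such that $U=z-\LL_Zu_t$ annihilates all $(\LL_\omega u_t)^\flat$.

Consider the derivative of $E(u)-F_t(u,a)$ at $(u_t,a_t)$. Its range is annihilated by $z$, because $F_t$ vanishes on $A_t$. It is also annihilated by $\LL_Zu_t$, as one sees by differentiating~\eqref{identity} and using $E(u_t)=F_t(u_t,a_t)$. Thus $U$ annihilates the range of $D\Psi_t(u_t,0,a_t)$, so $U=0$ and $z=\LL_Zu_t$. Finally, $Z$ vanishes on each $\sigma_t$, since $z$ does and $D_{u_t,t}$ is injective.

\smallskip
\emph{Step 5: smoothing.}
Fix a small $t>0$. In each hole choose a convex ball $B_\sigma$ that contains the closure of $\sigma_t$ in its interior. Then $A^+$ lies in the interior of $A_t$. Lemma~\ref{lem_smooth}(1) provides a diffeomorphism $f$, as close to the identity as we wish, such that $f^*u_t$ is a smooth solution near $A^+$. By Lemma~\ref{lem_regular}(1), the set $f(A^+)$ is regular for $u_t$. Hence $A^+$ is regular for $f^*u_t$. Let $u^+$ be a smooth pair that equals $f^*u_t$ near $A^+$ and is close to it in $W^{2,p}(X)$. Then $u^+$ is as close to $u_*$ in $W^{2,p}(X)$ as we wish, and the required estimate follows.
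\end{proof}

\section{Solutions outside a totally disconnected set}\label{sec_proofs}

Iterating Proposition~\ref{prop_step} will make the holes small in diameter. To make their total volume small as well, we insert local solutions before each step.

\begin{lem}\label{lem_local}
Let $(g,\phi)$ be a smooth pair on $M$, where $\phi$ is a diffeomorphism in case~\eqref{eq_T}. Given $x\in M$ and $\eta>0$, there exists a smooth metric $g'$ near $x$ with $|g'-g|<\eta$ such that $(g',\phi)$ is a solution and all sufficiently small balls about $x$ are regular.
\end{lem}

\begin{proof}
In case~\eqref{eq_T}, the tensor field $\phi^*T$ is non-degenerate. DeTurck's theorem (\cite{D81} or \cite[Chapter~5]{B87}) gives a smooth metric $g'$ near $x$ with $\Ric(g')=\phi^*T$. His construction starts from an arbitrary inner product at $x$ and changes it by an arbitrarily small amount, so we may assume that $|g'-g|<\eta$ near $x$. The Bianchi identity implies $\Delta_{g'}\phi=0$, and Lemma~\ref{lem_regular}(2) applies.

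In case~\eqref{eq_E}, apply Proposition~\ref{prop_step} with $X=S^n$ and $A=\emptyset$. We obtain an Einstein metric near a regular set $A^+$. By Lemma~\ref{lem_regular}(1), every ball in $A^+$ is regular. Transplant a neighborhood of an interior point of $A^+$ to a neighborhood of $x$, using a diffeomorphism whose differential at that point is an isometry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_A}]
If $M$ is closed, put $M_j=M$ for all $j\ge1$. Otherwise, exhaust $M$ by compact connected domains $M_j$ with smooth boundary such that $M_j\subset\Int M_{j+1}$. Let $M_0=A_0=\emptyset$ and $u_0=(g_0,\phi_0)$, where $\phi_0$ is the identity in case~\eqref{eq_T} and the constant map in case~\eqref{eq_E}. We measure diameters and volumes with $g_0$.

We construct smooth pairs $u_j=(g_j,\phi_j)$ on $M$ and compact domains $A_j$ with the following properties:
\begin{enumerate}
\item $u_j$ is a solution near $A_j$, and $A_j$ is regular for $u_j$.
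\item $A_{j-1}\subset\Int A_j$, and $A_j$ is obtained from $M_j$ by removing the interiors of finitely many disjoint balls in $\Int M_j$. Their diameters and their total volume are less than $2^{-j}$.
\item $u_j=u_{j-1}$ outside $M_{j+1}$, and
$$
\|g_j-g_{j-1}\|_{C^0}+\|\phi_j-\phi_{j-1}\|_{C^1}+\|u_j-u_{j-1}\|_{W^{2,p}(A_{j-1})}<\eta_j.
$$
\end{enumerate}
Here the numbers $\eta_j>0$ can be taken as small as we wish. In case~\eqref{eq_T}, we take them so small that all $\phi_j$ and their limit lie in a given strong $C^1$ neighborhood of the identity that consists of diffeomorphisms.

Suppose that $u_{j-1}$ and $A_{j-1}$ have been constructed. By Lemma~\ref{lem_local} and Vitali's covering theorem, we can find finitely many disjoint balls in $\Int M_j\setminus A_{j-1}$ whose union $A$ with $A_{j-1}$ fills $M_j$ up to a set of volume less than $2^{-j}$, and near each of which we have a local solution as in the lemma. Insert these solutions into $u_{j-1}$ using cutoff functions. This changes the metric by an arbitrarily small amount in $C^0$ and does not affect it near $A_{j-1}$. The new pair is a solution near $A$, and $A$ is regular for it.

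Let $X=M$ if $M$ is closed, and let $X$ be the double of $M_{j+2}$ otherwise. Extend the pair from $M_{j+1}$ to a smooth pair on $X$. To extend the map, compose it with a smooth map $X\to M_{j+2}$ that is the identity on $M_{j+1}$. Choose a smooth triangulation of $X$ in which $A$ and $M_j$ are subcomplexes and the simplices in $M_j$ have diameter less than $2^{-j}$; see~\cite{M66}. Proposition~\ref{prop_step} yields $u^+$ and $A^+$.

Put $A_j=A^+\cap M_j$. Every component of $X\setminus A_j$ meets $X\setminus A^+$, so $A_j$ is regular by Lemma~\ref{lem_regular}(1). Using a cutoff function fixed in advance, define $u_j$ to be $u^+$ near $M_j$ and $u_{j-1}$ outside $M_{j+1}$. Then (1)--(3) hold.

Let $U=\bigcup A_j$ and $C=M\setminus U$. By~(2), the set $C$ is closed, totally disconnected and of measure zero. None of the balls removed at a stage $j\ge i$ meets $\partial M_i$ or $\partial M_{i-1}$. For each $i$, choose a large $j$ and take those balls of stage $j$ that lie in $M_i\setminus M_{i-1}$. Together they form a locally finite family of disjoint balls, of arbitrarily small total volume, whose interiors cover~$C$.

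If the $\eta_j$ decrease fast enough, the pairs $u_j$ converge to a pair $(g_\infty,\phi_\infty)$. The metric $g_\infty$ is continuous and as close to $g_0$ as we wish in the strong $C^0$ topology. The convergence takes place in $W^{2,p}(A_i)$ for each $i$, so the limit is a solution of class $W^{2,p}_{\rm loc}$ on~$U$.

In case~\eqref{eq_T}, the map $\phi_\infty$ is a $C^1$ diffeomorphism close to the identity. The metric $g=(\phi_\infty^{-1})^*g_\infty$ is continuous and close to $g_0$. By Lemma~\ref{lem_smooth}(3), it is smooth off $\phi_\infty(C)$, and it satisfies $\Ric(g)=T$ there. The set $\phi_\infty(C)$ has all the properties established for $C$. For the covering by balls, use the images of the above balls under a smooth diffeomorphism sufficiently close to $\phi_\infty$.

In case~\eqref{eq_E}, Lemma~\ref{lem_smooth}(2) gives a diffeomorphism $f$ of $U$ such that $f^*g_\infty$ is a smooth Einstein metric. We can take $f$ so close to the identity that $f^*g_\infty-g_\infty$ is as small as we wish and tends to zero at $C$. Define $g$ to be $f^*g_\infty$ on $U$ and $g_\infty$ on $C$.
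\end{proof}

The corollary follows at once. If $M$ is closed, $C$ is covered by finitely many disjoint balls of small total volume. Joining them by thin tubes along a tree produces one ball of small volume, and we mollify $g$ in its interior.

\begin{proof}[Proof of Theorem~\ref{main_B}]
Let $M$ be non-compact. Theorem~\ref{main_A} provides a smooth Einstein metric on the complement of a locally finite family of disjoint balls. This complement is diffeomorphic to $M\setminus\Sigma$, where $\Sigma$ is a closed discrete set.

We now use a standard argument; cf.~\cite[Section~4.3]{EM02}. Exhaust $M$ by compact sets whose complements have no relatively compact components. Join each point of $\Sigma$ to infinity by a properly embedded ray that avoids all the sets of the exhaustion not containing this point. The rays form a locally finite family, and by general position we may assume that they are disjoint. Each ray has a neighborhood modeled on a half-line in $\R^n$, and removing the ray does not change the diffeomorphism type. Hence the complement of the rays is an open subset of $M\setminus\Sigma$ diffeomorphic to $M$. Pull back the Einstein metric.

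A compact manifold with non-empty boundary embeds in its own interior, so the second assertion follows from the first.
\end{proof}

\section{Examples}\label{sec_examples}

We conclude with three situations in which a global solution, or an invariant one, fails to exist.

\begin{example}
Let $T=cg_1$, where $g_1$ is the metric of constant curvature $1$ on $S^n$. If $c>n-1$, then no smooth metric on $S^n$ has Ricci curvature $T$; see~\cite{DKo84}. For $n\ge4$ and every $c\ne0$, our corollary yields smooth metrics that solve~\eqref{eq_T} outside a ball of arbitrarily small volume. The obstruction of DeTurck and Koiso can thus be confined to such a ball, but it shows that the set $C$ in Theorem~\ref{main_A} cannot be dispensed with.
\end{example}

\begin{example}
On the Wallach space $SU(3)/\mathbb T^2$, the computations in~\cite{PZ23} indicate an open set of invariant positive-definite tensors $T$ no multiple of which is the Ricci curvature of an invariant metric. For each such $T$ and each $c\ne0$, the equation $\Ric(g)=cT$ has a smooth solution on a connected open set of full measure. This solution extends to a continuous metric on the whole space, which may be chosen $C^0$-close to any given invariant metric.
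\end{example}

\begin{example}
By the Hitchin--Thorpe inequality~\cite[Chapter~6]{B87}, the connected sum of five or more copies of $\mathbb{CP}^2$, all with the same orientation, admits no Einstein metric. The same holds for $\mathbb T^4\#\mathbb{CP}^2$. By Theorem~\ref{main_B}, once a single point is removed, each of these manifolds carries Einstein metrics with positive, zero and negative scalar curvature.
\end{example}

\end{document}
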